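# A short proof of the temporal exploration bound, and a near-linear improvement

Claude

*Autonomous unpublished manuscript*

## Abstract

Bastide, Groenland, Michel, Rambaud and Smolarova proved that every always-connected temporal graph with $n$ vertices and average temporal maximum degree $D$ can be explored in $O(n^{3/2}\sqrt{D\log n})$ steps. We give a one-page proof from first principles, based on a single potential function. It also removes the logarithm: $7n^{3/2}\sqrt D$ steps suffice. A second, independent argument gives $O(Dn\log^3(2n/D))$, which is optimal up to a factor $O(\log^2(2n/D))$.

## 1. Introduction

An *always-connected temporal graph* is a sequence $G=(G_1,G_2,\dots)$ of connected graphs, called *snapshots*, on a common set $V$ of $n\ge2$ vertices. A *walk from time $s$ to time $t$* is a sequence of vertices $(v_s,\dots,v_t)$ such that, in each *step* $i$ with $s<i\le t$, either $v_{i-1}=v_i$ or $v_{i-1}v_i\in E(G_i)$.

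The *exploration time* $\mathrm{T_{EXP}}(G)$ is the least $T$ such that, from every starting vertex, some walk from time $0$ to time $T$ visits all of $V$. Put
$$d(v)=\max_t \deg_{G_t}(v),\qquad D=\frac1n\sum_{v\in V}d(v).$$
The number $D$ is the *average temporal maximum degree*, and $1\le D\le n-1$. We write $\log$ for $\log_2$.

### Previous results

Michail and Spirakis [9] introduced the problem. One always has $\mathrm{T_{EXP}}(G)\le(n-1)^2$, and Erlebach, Hoffmann and Kammer [4] showed that quadratic time can be necessary. For snapshots of bounded degree, Erlebach and Spooner [6] proved the bound $O(n^2/\log n)$. Erlebach, Kammer, Luo, Sajenko and Spooner [5] improved it to $O(n^{7/4})$.

The best known bound in terms of $D$ is the main theorem of Bastide, Groenland, Michel, Rambaud and Smolarova [2]:
$$\mathrm{T_{EXP}}(G)=O\big(n^{3/2}\sqrt{D\log n}\big).$$
We know of no essentially different proof of it. Adamson and Spirakis [1] extended the same sequence of lemmas to several agents, and deduced the bound $O(n^{4/3}w^{9/2}\log^{5/2}n)$ when the union of the snapshots has treewidth $w$.

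Carnevale [3] proved a lower bound of $\Omega(Dn\log(2n/D))$. For a different parameter, the number $q$ of vertex colour classes in the 2-dimensional Weisfeiler–Leman colouring, Kammer, Kiefer and Meintrup [8] proved the upper bound $O(qn\log^3n)$.

### What is new

Our main contribution is a short proof of the theorem of [2], in the following stronger form.

**Theorem 1.** *Every always-connected temporal graph satisfies $\mathrm{T_{EXP}}(G)\le 7n^{3/2}\sqrt D$.*

In [2] the sequence has $n^2$ snapshots. Repeating the last one forever changes neither $D$ nor $\mathrm{T_{EXP}}(G)$, so Theorem 1 covers that formulation.

The proof in [2] has four stages:

1. A count using forward and backward reachability shows that every large vertex set contains two vertices joined by a short walk.
2. Two nested greedy procedures turn this into a small dominating set, at the cost of a logarithm.
3. Dominating sets are chained over subintervals of a tuned length, giving a walk through many unvisited vertices.
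4. Such walks are concatenated, and a dyadic sum bounds their number.

We replace the first three stages by one lemma, proved by summing one inequality over edges and steps. It uses no backward reachability, dominating sets, subintervals or tuned parameters. We keep the concatenation scheme of the fourth stage, whose analysis becomes one line. **Section 2 is the entire proof**, and it relies on no outside result.

Section 3 goes further, by an independent and somewhat longer argument.

**Theorem 2.** *Every always-connected temporal graph satisfies $\mathrm{T_{EXP}}(G)\le 60\,Dn\log^3(2n/D)$.*

This reduces the gap to Carnevale's lower bound from a polynomial factor to $O(\log^2(2n/D))$.

## 2. The short proof

We use the standard *reachability fact* [4, 9]: the set of vertices reachable from a given vertex grows in every step until it equals $V$. This holds because each snapshot has an edge leaving every nonempty proper subset of $V$. In particular, any vertex can reach any other within any $n-1$ consecutive steps.

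**Lemma 3.** *Let $X\subseteq V$. During any $n$ consecutive steps, some walk visits at least $\sqrt{|X|/(3D)}$ distinct vertices of $X$.*

*Proof.* Number the steps $1,\dots,n$. All walks in this proof start at time $0$, at an arbitrary vertex, and end by time $n$. The *score* of a walk is the number of distinct vertices of $X$ that it visits. Let $m$ be the largest score.

Among the walks that end at $v$ at time $t$, call those of highest score *best*. Let $f_t(v)$ be their score, and let
$$A_t(v)=\{x\in X:\ \text{every best walk ending at $v$ at time $t$ visits }x\}.$$
Then $|A_t(v)|\le f_t(v)\le m$, and $x\in A_t(x)$ for every $x\in X$.

If $u=v$ or $uv\in E(G_t)$, then
$$f_t(v)\ge f_{t-1}(u),\quad\text{and equality implies}\quad A_t(v)\subseteq A_{t-1}(u).\tag{1}$$
Indeed, every best walk ending at $u$ at time $t-1$ extends by one step to $v$. In the case of equality, the extension is a best walk and visits the same vertices of $X$.

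Define the *potential* of $v$, and its *gain* in step $t$, by
$$\varphi_t(v)=2m\,f_t(v)-|A_t(v)|\in[0,2m^2],\qquad g_t(v)=\varphi_t(v)-\varphi_{t-1}(v).$$
If $f_t(v)>f_{t-1}(v)$, then $g_t(v)\ge 2m-m=m$. Otherwise, (1) with $u=v$ gives $g_t(v)=|A_{t-1}(v)\setminus A_t(v)|$. So all gains are nonnegative.

We claim that every edge $uv$ of $G_t$ satisfies
$$|A_{t-1}(v)\setminus A_{t-1}(u)|\le g_t(u)+g_t(v).\tag{2}$$
If $f$ increases at $u$ or at $v$ in step $t$, the right side is at least $m$, so (2) holds. Otherwise, (1) gives
$$f_t(v)\ge f_{t-1}(u)=f_t(u)\ge f_{t-1}(v)=f_t(v).$$
Equality holds throughout, so $A_t(v)\subseteq A_{t-1}(u)$. The left side of (2) is therefore at most $|A_{t-1}(v)\setminus A_t(v)|=g_t(v)$, proving the claim.

Now take a spanning tree of $G_t$, with any root $z$. Each $x\in X\setminus A_{t-1}(z)$ belongs to $A_{t-1}(x)$. So on the path from $x$ to $z$ there is a vertex $v$, with parent $u$, such that $x\in A_{t-1}(v)\setminus A_{t-1}(u)$. Summing (2) over the edges of the tree gives
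$$|X|-m\le\sum_{v\in V}d(v)\,g_t(v).$$
Sum this over $t=1,\dots,n$. The gains telescope, so
$$n(|X|-m)\le\sum_{v\in V} d(v)\cdot2m^2=2Dnm^2.$$
Hence $|X|\le m+2Dm^2\le3Dm^2$. ∎

*Proof of Theorem 1.* Proceed in rounds of $2n$ steps. Suppose that $k\ge1$ vertices are unvisited at the start of a round. Apply Lemma 3 to these vertices and the last $n$ steps of the round. Use the first $n$ steps to reach the start of the resulting walk, and then follow it. If $k'$ vertices remain unvisited, then
$$\sqrt k-\sqrt{k'}\ \ge\ \frac{k-k'}{2\sqrt k}\ \ge\ \frac1{2\sqrt{3D}}.$$
So there are at most $2\sqrt{3Dn}$ rounds. They take at most $4\sqrt3\,n^{3/2}\sqrt D<7n^{3/2}\sqrt D$ steps. ∎

## 3. A near-linear bound

To prove Theorem 2, we show that $4r$ steps suffice for a random jump that spreads over at least $r$ destinations and preserves a fixed distribution. We then interleave jumps of all scales, so that the walk rarely returns to a place it has already visited. The only outside result used is the max-flow min-cut theorem [7]: in a finite network, the maximum value of a flow equals the minimum capacity of a source–sink cut.

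Put $b=\lceil D\rceil$ and $\Lambda=1+\log(n/b)$. Note that $b<n$. Give each vertex $v$ its own set of $d(v)+b$ *ports*. The total number of ports is $N\le2bn$.

For each $t$, assign to every edge of $G_t$ one port at each of its ends, so that no port serves two edges of $G_t$. A walk from or to a port means a walk from or to its vertex.

### 3.1 One jump

**Lemma 4.** *Let $1\le r\le n$ be an integer, and fix $4r$ consecutive steps. Write $p\to q$ if some walk during these steps leads from port $p$ to port $q$. There is a doubly stochastic matrix $K$, indexed by the ports, whose entries are at most $1/r$ and which has $K(p,q)>0$ only if $p\to q$.*

The marking argument below adapts the "recording" argument in the key lemma of [2].

*Proof.* Number the steps $1,\dots,4r$. Form a network with a left and a right copy of each port. Add arcs of capacity $r$ from the source to each left port, and from each right port to the sink. Whenever $p\to q$, add an arc of capacity $1$ from left $p$ to right $q$. A flow of value $rN$, divided by $r$, gives the required matrix.

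Consider a cut. Let $S$ be the set of left ports on its source side, and put $c(q)=|\{p\in S:p\to q\}|$. The cut has capacity at least $r(N-|S|)+\sum_q\min\{r,c(q)\}$. So it suffices to prove
$$\sum_q\min\{r,c(q)\}\ge r|S|.\tag{3}$$

If $|S|\le r$, the left side counts the pairs $(p,q)$ with $p\in S$ and $p\to q$. Each port reaches at least $r$ ports by the reachability fact, so (3) holds.

Assume now that $|S|>r$. Call $p\in S$ *poor* if $c(p)<r$. Every other port of $S$ contributes $r$ to the left side of (3). It remains to show that the ports outside $S$ contribute at least $r$ times the number of poor ports.

*Marking.* Fix a poor port $p$. For a vertex $y$, let $\alpha(y)$ be the earliest time at which a walk starting from $p$ at time $0$ can be at $y$. Let $\beta(y)$ be the latest time from which a walk starting at $y$ can reach $p$ by time $4r$. These times range over $0,\dots,4r$; if no such time exists, use $+\infty$ and $-\infty$ respectively.

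For each step $t$, the set
$$R_t=\{y\in V:\ \alpha(y)\le t-1\ \text{ and }\ \beta(y)\ge t\}$$
contains the vertex of $p$. It is not all of $V$, since otherwise $c(p)=|S|>r$. So we can choose an edge $xy\in E(G_t)$ with $x\in R_t$ and $y\notin R_t$. We say that $p$ *marks*, in step $t$, the port of this edge at $y$.

Crossing the edge in either direction shows that
$$\alpha(y)\le t\quad\text{and}\quad\beta(y)\ge t-1.\tag{4}$$
In particular, every port $q$ marked by $p$ satisfies both $p\to q$ and $q\to p$.

*Each poor port $p$ marks at least $r$ ports outside $S$.* Since $y\notin R_t$, one of the inequalities in (4) is an equality. So $p$ uses any given $y$ in at most two steps, and marks at least $2r$ distinct ports. All of them reach $p$, so at most $c(p)<r$ of them lie in $S$.

*Each port $q$ is marked by at most $\min\{r,c(q)\}$ poor ports.* Every port that marks $q$ reaches $q$, which gives the bound $c(q)$. For the bound $r$, let $t$ be the last step in which $q$ is marked, say by $p$ using the edge $xy$, where $y$ is the vertex of $q$. Suppose that $p'$ marks $q$ in step $t'\le t$.

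- If $t'<t$, then by (4), $p'$ reaches $y$ by time $t-1$, and from there a walk continues to $p$.
- If $t'=t$, then $p'$ used the same edge $xy$, because $q$ serves only one edge of $G_t$. So $p'$ reaches $x$ by time $t-1$, and from there a walk continues to $p$.

In both cases $p'\to p$. Hence at most $c(p)<r$ ports mark $q$.

Counting the pairs $(p,q)$ in which $p$ marks $q\notin S$ now shows that $\sum_{q\notin S}\min\{r,c(q)\}$ is at least $r$ times the number of poor ports. This proves (3). ∎

### 3.2 Interleaving the jumps

**Lemma 5.** *Starting at any given time, there is a probability distribution on walks of at most $4n\Lambda$ steps under which every vertex is visited with probability at least $1/(6b\Lambda)$.*

*Proof.* Let $\ell=\lceil n/b\rceil\ge2$. For $1\le i<\ell$, let $r_i$ be $b$ times the largest power of two dividing $i$. The sequence begins
$$b,\ 2b,\ b,\ 4b,\ b,\ 2b,\ b,\ 8b,\ \dots$$
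and satisfies $r_i\le bi<n$. At most $\Lambda$ different values occur, and the value $2^hb$ occurs at most $n/(2^hb)$ times. Hence $\sum_i r_i\le n\Lambda$.

Take consecutive blocks of $4r_1,\dots,4r_{\ell-1}$ steps, and let $K_i$ be the matrix that Lemma 4 gives for block $i$. Let $Y_1$ be a uniformly random port, and draw $Y_{i+1}$ from $K_i(Y_i,\cdot)$. Every outcome of this Markov chain is realised by a walk of at most $4n\Lambda$ steps. Each $Y_i$ is uniform, because the matrices are doubly stochastic.

Fix a vertex $v$ and a set $Q$ of $b$ of its ports. Let $Z$ be the number of indices $i$ with $Y_i\in Q$. Then
$$\mathbb E Z=\frac{\ell b}{N}\ge\frac1{2b}.$$

For $i<j$, one of the $j-i$ consecutive integers $i,\dots,j-1$ is divisible by a power of two greater than $(j-i)/2$. So one factor of the product $K_i\cdots K_{j-1}$ has all entries at most $2/(b(j-i))$. Multiplying on either side by a doubly stochastic matrix averages entries, so it cannot increase the largest one. Therefore, for every port $p$,
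$$\mathbb P(Y_j\in Q\mid Y_i=p)\le\frac2{j-i}.$$

Condition on the first index $i$ with $Y_i\in Q$, and on the value of $Y_i$. The Markov property gives
$$\mathbb E[Z\mid Z>0]\le1+\sum_{h=1}^{\ell-1}\frac2h\le1+2\Lambda\le3\Lambda.$$
So $v$ is visited with probability at least
$$\mathbb P(Z>0)=\frac{\mathbb EZ}{\mathbb E[Z\mid Z>0]}\ge\frac1{6b\Lambda}.\qquad∎$$

*Proof of Theorem 2.* Again proceed in rounds. Apply Lemma 5 from the time $n$ steps after the round begins. By averaging, one of its walks visits at least a $1/(6b\Lambda)$ fraction of the unvisited vertices, and in particular at least one of them. Use the first $n$ steps to reach the start of this walk, and then follow it. The round takes at most $5n\Lambda$ steps.

After $\lceil6b\Lambda\ln(n/b)\rceil$ rounds, at most $b$ vertices are unvisited, and at most $b$ further rounds visit them. The number of rounds is therefore at most
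$$6b\Lambda(\Lambda-1)+1+b\le6b\Lambda^2.$$
Since $D\le b\le2D$, the total time is at most $30bn\Lambda^3\le60Dn\log^3(2n/D)$. ∎

### 3.3 Consequences

The parameter $D$ is at most the largest degree in any snapshot, and at most the average degree of the union of the snapshots. Theorem 2 therefore gives exploration time $O(n\log^3n)$ when the snapshots have bounded degree or their union is planar. In both cases the known lower bound is $\Omega(n\log n)$ [4]. When the union has treewidth $w$, the theorem gives $O(wn\log^3n)$.

Bastide et al. [2] also prove that the expected exploration time is $O(Dn\log^3n)$ when the snapshots are independent samples from a fixed distribution on connected graphs, with $D$ computed over its support. Theorem 2 gives this bound for every such sequence of snapshots, with no randomness assumption. It does not recover their additional conclusion that the visiting order can be fixed before sampling.
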